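\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\cV}{\check{V}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\CC}{\mathfrak{C}}
\newcommand{\vv}{\tilde{v}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\RR}{\mathcal{R}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\Sel}{Sel}
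\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\title{\bf A global Galois action in the $p$-adic Langlands program for $U(2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a definite unitary group in two variables for a CM extension $\K/F$, let $d=[F:\Q]$, and let $p>3$ split completely in $\K$. No Galois group acts on the completed cohomology $\hat{H}^0$ of $G$. We prove that its image under Colmez's functor nevertheless carries $d$ commuting actions of the \emph{global} Galois group, permuted by $S_d$, which restrict to the $d$ local actions. This holds integrally, at every maximal ideal of the Hecke algebra, with no hypothesis on the residual representation. It is a form of strong local-global compatibility that remains true at reducible points, where the usual tensor product formula fails. For $d>1$ we compute the eigenspaces at unobstructed endoscopic points. They are governed by a $p$-adic multiplicity formula, in which the representations excluded by Arthur's sign appear with multiplicities given by global Galois cohomology.
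\end{abstract}

\section{Introduction}

Local-global compatibility in the $p$-adic Langlands program predicts that the eigenspace of a Galois representation $\rho$ in completed cohomology is a sum of copies of $\hat{\otimes}_{v|p}B(\rho_v)$, where $B(\cdot)$ is the $p$-adic local Langlands correspondence. Emerton \cite{Em1} proved this for modular curves, when $\bar{\rho}$ is irreducible and satisfies mild conditions at $p$. Chojecki and Sorensen \cite{CS1,CS2} carried his method over to definite unitary groups in two variables, when $\bar{\rho}$ is irreducible at each place above $p$.

\medskip

\noindent Later work has gone in two directions. Patching describes the whole of completed cohomology, under Taylor--Wiles hypotheses \cite{GN,JNW}. The theory of blocks \cite{Pas,PT} needs no such hypotheses, and Pan \cite{Pan} used it to prove a compatibility of pseudo-characters. This sees the local representations only up to semisimplification. The conjectures of Zhu \cite{Zhu} and Emerton--Gee--Hellmann \cite{EGH} suggest that there is one statement covering all points, and that at a reducible $\rho$ it involves the global extensions between the constituents of $\rho$.

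\medskip

\noindent We prove such a statement for $U(2)$. The main differences with \cite{CS1} are the following.

\begin{itemize}
\item Nothing is assumed about $\bar{\rho}$. It may be reducible, globally or locally, with arbitrary constituents.
\item We do not map a deformation of a mod $p$ representation into $\hat{H}^0$. We apply Colmez's functor to $\hat{H}^0$, and show that the resulting representation of the local Galois groups is global.
\item At endoscopic points, the eigenspace is not a multiple of $\hat{\otimes}_{v|p}B(\rho_v)$, and geometric points need not be classical. We determine what happens instead.
\end{itemize}

\noindent We need some notation. Let $F$ be totally real of degree $d$, let $\K/F$ be a CM extension, and let $p>3$ split completely in $\K$. Choose a place $\vv$ of $\K$ over each $v|p$. Let $U$ be a unitary group in two variables for $\K/F$, compact at infinity and split above $p$. Put $G=\mathrm{Res}_{F/\Q}U$. The places $\vv$ identify $G(\Q_p)$ with $G_p=\prod_{v|p}G_v$, where $G_v=\GL_2(\Q_p)$.

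\medskip

\noindent Fix a tame level $K^p=\prod K_v$. Let $\Sigma$ consist of the places above $p$ and those where $K_v$ is not hyperspecial. Let $\Gamma\subset\Gamma_F$ be the Galois groups over $\K$ and $F$ of the maximal extension of $\K$ unramified outside $\Sigma$, and let $c\in\Gamma_F$ be a complex conjugation. We write $\Gamma_v\to\Gamma$ for the local Galois group at $\vv$, put $\Gamma_p=\prod_{v|p}\Gamma_v$, and denote the cyclotomic character by $\epsilon$.

\medskip

\noindent Let $E/\Q_p$ be a large finite extension, with integers $\OO$, uniformizer $\varpi$ and residue field $k$. Fix a continuous $\OO^\times$-valued character $\zeta$ of the center. Let $\hat{H}^0$ be the module of continuous functions $G(\Q)\backslash G(\A_f)/K^p\to\OO$ with central character $\zeta$. Let $\m$ be \emph{any} maximal ideal of its completed Hecke algebra, and let $\T$ be the localization at $\m$. There is a pseudo-character $t:\Gamma\to\T$, whose determinant $\psi$ takes values in $\OO^\times$. Put
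$$
M=\Hom_{\OO}(\hat{H}^0_{\m},\OO),\qquad \VV=\cV(M).
$$
Here $\cV$ is Colmez's functor, applied at all $v|p$. It is defined on a category $\CC$ of compact $G_p$-modules, recalled in Section 2. By construction, $\VV$ is a representation of the product $\Gamma_p$ of the \emph{local} Galois groups.

\begin{thm}\label{main}
For every $K^p$, $\zeta$ and $\m$, the following hold.
\begin{itemize}
\item[(a)] $\VV$ is a faithful, finitely generated, Cohen--Macaulay $\T$-module of dimension $2d+1$. It determines $M$: for all $N\in\CC$,
$$
\Hom_{\CC}(N,M)\overset{\sim}{\longrightarrow}\Hom^{cts}_{\Gamma_p}(\cV(N),\VV).
$$
\item[(b)] For each $v|p$, the action of $\Gamma_v$ on $\VV$ is the restriction of a unique continuous $\T$-linear action of $\Gamma$ in which $g^2-t(g)g+\psi(g)=0$ for all $g\in\Gamma$. These $d$ actions of $\Gamma$ commute.
\item[(c)] The action of $\Gamma^d$ extends canonically to $\Gamma^d\rtimes S_d$.
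\end{itemize}
\end{thm}

\noindent Thus $\VV$ has the kind of symmetry that Nekov\'a\v{r} and Scholl \cite{NS} predict for the cohomology of Shimura varieties, although the arithmetic manifolds of $G$ are finite sets. The heart of the theorem is (b).

\medskip

\noindent By a \emph{point} we mean an $\OO$-algebra map $x:\T\to\kappa$, where $\kappa=E$ or $k$. Let $\rho_x$ be the associated semisimple representation of $\Gamma$, whose constituents we take to be absolutely irreducible over $\kappa$. Let $\Pi_x$ be the $x$-eigenspace in $\hat{H}^0\otimes_{\OO}\kappa$. When $\kappa=k$, the symbol $B(\cdot)$ denotes the mod $p$ correspondence. The familiar forms of compatibility follow at once from Theorem \ref{main}.

\begin{thm}\label{irr}
\begin{itemize}
\item[(a)] If $t$ is residually absolutely irreducible, so that it is the trace of some $\rho_{\m}:\Gamma\to\GL_2(\T)$, then $\VV\simeq\NN\otimes_{\T}\rho_{\m}^{\boxtimes d}$ for a faithful Cohen--Macaulay module $\NN$.
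\item[(b)] Let $x$ be a point at which no $(\rho_x|_{\Gamma_v})^{ss}$ is a twist of $1\oplus\epsilon$. Then there is a nonzero $G_p$-map $\hat{\otimes}_{v|p}B(\rho_x|_{\Gamma_v})\to\Pi_x$. If $\rho_x$ is irreducible, $\Pi_x$ is a finite direct sum of copies of $\hat{\otimes}_{v|p}B(\rho_x|_{\Gamma_v})$.
\end{itemize}
\end{thm}

\noindent Our main application concerns reducible points. Call $x:\T\to E$ \emph{endoscopic} if $\rho_x=\chi_1\oplus\chi_2$ with $\chi_i\chi_i^c=\epsilon$. Put $\chi=\chi_1/\chi_2$. Let $\Phi$ run over the $p$-adic CM types, that is, the sets containing exactly one place of $\K$ over each $v|p$. Set
$$
\pi_{\Phi}=\underset{\vv\in\Phi}{\hat{\bigotimes}}\Ind(\chi_1\otimes\chi_2\epsilon^{-1})\ \hat{\otimes}\ \underset{\vv\notin\Phi}{\hat{\bigotimes}}\Ind(\chi_2\otimes\chi_1\epsilon^{-1}),
$$
where $\Ind$ is unnormalized continuous induction from the upper triangular Borel of $G_v$. Then $\hat{\otimes}_{v|p}B(\rho_x|_{\Gamma_v})=\bigoplus_\Phi\pi_\Phi$ under hypothesis (1) below. We also set
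$$
\sgn(\Phi)=(-1)^{\#\{v:\,\vv\notin\Phi\}},\qquad
\Sel_\Phi(\chi)=\ker\Big(H^1(\Gamma,\chi)\to\bigoplus_{w\in\Phi}H^1(\K_w,\chi)\Big).
$$

\begin{thm}\label{endo}
Suppose $d>1$. Let $x$ be an endoscopic point such that
\begin{itemize}
\item[(1)] $\chi|_{\Gamma_v}\neq1,\epsilon^{\pm1}$ for all $v|p$,
\item[(2)] $H^2(\Gamma,\chi)=0$.
\end{itemize}
Then $\Pi_x\simeq\Pi_+^{m_+}\oplus\Pi_-^{m_-}$ for integers $m_\pm\geq0$, not both zero. The Banach representations $\Pi_\pm$ depend only on $\chi_1,\chi_2$ and $\Sigma$, and there are exact sequences
$$
0\longrightarrow\bigoplus_{\sgn\Phi=\pm}\pi_\Phi\longrightarrow\Pi_\pm\longrightarrow\bigoplus_{\sgn\Phi=\mp}\pi_\Phi\otimes H^1(\Gamma,\chi)\longrightarrow0 .
$$
Moreover, for every $\Phi$,
$$
\dim\Hom_{G_p}(\pi_\Phi,\Pi_x)=m_{\sgn\Phi}+m_{-\sgn\Phi}\cdot\dim\Sel_\Phi(\chi).
$$
\end{thm}

\noindent We construct $\Pi_\pm$ explicitly in 3.3. At geometric points we get the following counterpart of the Fontaine--Mazur theorem of \cite{CS1}. Let $\Phi_x$ be the set of $w|p$ at which $\chi$ agrees with a negative power of $\epsilon$ on an open subgroup of inertia.

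\begin{cor}\label{FM}
Suppose $d>1$. Let $x$ be an endoscopic point with $\rho_x$ de Rham, such that the Hodge--Tate weights of $\chi$ are nonzero and congruent mod $2$. Then (1) and (2) hold, and $\Pi_x$ is not a direct sum of copies of $\hat{\otimes}_{v|p}B(\rho_x|_{\Gamma_v})$. The integer $m_{\sgn\Phi_x}$ is the classical multiplicity $\sum_\pi m(\pi)\dim(\pi_f^p)^{K^p}$, the sum being over the automorphic $\pi$ with $\rho_\pi\simeq\rho_x$. There are examples in which it is zero. In these, $x$ is not classical and $\hat{\otimes}_{v|p}B(\rho_x|_{\Gamma_v})$ does not embed in $\Pi_x$.
\end{cor}

\noindent The proof of Theorem \ref{main} uses no patching. At the generic points of $\Spec\T$, the groups $\Gamma_v$ and $\Gamma$ generate the same quaternion algebra, so $\Gamma$ acts on $\VV$ with denominators. We must remove these along the divisor where $t|_{\Gamma_v}$ is reducible. There, the abelian quotients of $\VV$ come from ordinary parts. The shape of ordinary Galois representations gives exactly the divisibility needed. A depth argument disposes of the remaining locus, which has codimension at least two.

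\medskip

\noindent Three limitations should be stated. We still need $p$ to split, so we do not reach $\GL_2(L)$ for $L\neq\Q_p$. We do not identify $\NN$ with the dualizing module, as the conjectures in \cite{Zhu,EGH} would have it at minimal level. Finally, Theorem \ref{main} applies to reducible points that are not endoscopic, but we do not compute the multiplicities there.

\medskip

\noindent {\it Sources of ideas}. The density argument in 2.3 is Emerton's, in the form given by Pan. Bounding Hecke algebras by means of Iwasawa modules goes back to \cite{GN} and \cite[\S3.6]{Pan}. Generating a plectic action from local operators is an idea of Nekov\'a\v{r} \cite{Nek}. Jiang and Pan \cite{JP} apply it at $p$, to a localization of the locally analytic completed cohomology of Hilbert modular varieties. The generalized matrix algebras are those of \cite{BC}. Non-classical endoscopic points were discovered by Ludwig \cite{Lu}. Johansson and Ludwig \cite{JL} explained them on the $\SL_2$-eigencurve by taking even and odd parts on a double cover, and Section 3 follows this idea.

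\section{Automorphic Galois representations and blocks}

\subsection{The pseudo-character}

We normalize class field theory so that $\epsilon$ corresponds to $z|z|$ on $\Q_p^\times$. An automorphic representation $\pi$ of $G(\A)$ has a Galois representation $\rho_\pi$, de Rham above $p$ and compatible with local Langlands at all split places \cite[Theorem 3]{CS1}. We twist it so that the trivial representation gives $1\oplus\epsilon$. Then $\rho_\pi^c\simeq\rho_\pi^\vee\otimes\epsilon$.

\medskip

\noindent The Hecke algebra is generated by the spherical operators at the split places outside $\Sigma$. The traces of the $\rho_\pi$ interpolate to $t$, and
\begin{equation}\label{pol}
t(g^c)=\epsilon(g)\psi(g)^{-1}t(g),\qquad \psi\psi^c=\epsilon^2,\qquad\psi|_{\Gamma_v}=\zeta_v\epsilon .
\end{equation}
The values of $t$ generate $\T$ topologically. So $\T$ is a quotient of a pseudo-deformation ring, and is a complete local Noetherian ring. We enlarge $E$ whenever convenient.

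\medskip

\noindent Let $\RR$ be the Cayley--Hamilton quotient of $\T[[\Gamma]]$. It is a finite $\T$-module \cite[Proposition 3.6]{WE}, hence is spanned by $\Gamma$. We use two facts about a Cayley--Hamilton algebra $\mathcal{S}$ of degree two over a ring $A$; see \cite[\S2]{Ch} and \cite[\S1.4]{BC}.
\begin{itemize}
\item On the open locus where the pseudo-character is absolutely irreducible, $\mathcal{S}$ is an Azumaya algebra of rank four.
\item Suppose $A$ is complete local, and the residual pseudo-character is a sum of two distinct characters. Let $e_1,e_2$ be complementary idempotents lifting the corresponding projectors. Then $e_i\mathcal{S}e_i=Ae_i$. In particular $bb'=t(bb')e_1$ and $b'b=t(bb')e_2$ for $b\in e_1\mathcal{S}e_2$ and $b'\in e_2\mathcal{S}e_1$. The elements $t(bb')$ cut out the reducible locus.
\end{itemize}

\subsection{Colmez's Montreal functor}

Fix $v|p$. Consider the Pontryagin duals of the locally admissible smooth $\OO$-torsion representations of $G_v$ with central character $\zeta_v$. This category is a product of blocks. Let $\CC_v$ be the block attached to $t|_{\Gamma_v}$ mod $\m$. Let $(R_v,\m_v)$ be the corresponding pseudo-deformation ring with determinant $\zeta_v\epsilon$. Let $\EE_v$ be the Cayley--Hamilton quotient of $R_v[[\Gamma_v]]$.

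\medskip

\noindent Colmez's functor \cite{Col} gives an exact covariant functor $\cV_v$ on $\CC_v$. We normalize it as in \cite{Pas}. It sends the dual of $B(\rho)$ to $\rho$, and the dual of $\Ind(\delta_1\otimes\delta_2\epsilon^{-1})$ to $\delta_1$.

\begin{thm}[Pa\v{s}k\=unas, Pa\v{s}k\=unas--Tung]\label{blocks}
\begin{itemize}
\item[(i)] $\CC_v$ has finitely many simple objects. Its center is $R_v$, and the endomorphism ring of a minimal projective generator is finite over $R_v$.
\item[(ii)] $\cV_v$ induces an $R_v$-linear equivalence from the quotient of $\CC_v$ by the objects with trivial $\SL_2(\Q_p)$-action to the category of pseudo-compact $\EE_v$-modules. The map $\OO[[\Gamma_v]]\to\EE_v$ is onto.
\end{itemize}
\end{thm}

\noindent {\it Proof}. See \cite[Theorem 1.5]{Pas} and \cite[Theorems 1.1--1.4, \S1.1, Proposition 3.1]{PT}. $\square$

\medskip

\noindent Call a prime of $R_v$ \emph{exceptional} if the pseudo-character there is $\delta_1+\delta_2$ with $\delta_1/\delta_2\in\{1,\epsilon^{\pm1}\}$. Let $\ee_v$ be the intersection of the exceptional primes. Since the determinant is fixed, there are finitely many of them, and $R_v/\ee_v$ is finite over $\OO$.

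\medskip

\noindent A smooth representation in the block with trivial $\SL_2(\Q_p)$-action is an $\OO$-module twisted by $\alpha\circ\det$, where $\alpha^2=\zeta_v$. It embeds in a principal series, so $R_v$ acts on it through the point $\alpha+\alpha\epsilon$. In particular $\ee_v$ kills it. A morphism $N\to N'$ in the quotient category is represented by a map $N_1\to N'/N_2$, where $\SL_2(\Q_p)$ acts trivially on $N/N_1$ and $N_2$. Therefore:
\begin{equation}\label{lift}
\text{\it if $f:\cV_v(N)\to\cV_v(N')$ is a morphism and $a\in\ee_v^2$, then $af$ lifts to $\CC_v$.}
\end{equation}

\subsection{Compatibility of pseudo-characters}

Put $H=\hat{H}^0_{\m}\otimes E/\OO$. This is an admissible representation of $G_p$ with Pontryagin dual $M$. It is locally admissible for each $G_v$.

\begin{prop}\label{ss}
$M$ lies in $\CC_v$, and $R_v$ acts on $M$ through the map $R_v\to\T$ given by $t|_{\Gamma_v}$.
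\end{prop}

\noindent {\it Proof}. We follow \cite[\S3.5]{Pan}, which treats quaternion algebras. For $\sigma\in\Gamma_v$, the universal traces of $\sigma$ in the centers of all the blocks define a bounded operator $t_v(\sigma)$ on $\hat{H}^0$. We must show that $t_v(\sigma)=t(\sigma)$.

We may shrink $K^p$ and twist by $\lambda\circ\det$, for a continuous automorphic character $\lambda$ of $U(1)$. This replaces $\zeta$ by $\zeta\lambda^2$. Since $U(1)$ has finitely many global units, the restriction of $\lambda$ to $\prod_{v|p}\Z_p^\times$ can be prescribed. As $p$ is odd, we may thus assume that $\zeta$ is algebraic on $\prod_{v|p}\Z_p^\times$.

Then the $G(\Z_p)$-algebraic vectors are dense in $\hat{H}^0\otimes E$; see \cite[Proposition 3]{CS1}, and \cite[\S3.2]{Pan} for the fixed central character. So it suffices to test the equality on subrepresentations $\xi_v\otimes\pi_v$, where $\pi$ is automorphic of weight $\xi$ and unramified at $p$. Such a subrepresentation is a unitary character, or else $\pi_v$ is generic. In the second case its universal unitary completion is $B(\rho_\pi|_{\Gamma_v})$ if $\rho_\pi|_{\Gamma_v}$ is irreducible \cite{BB,Pas2}. If $\rho_\pi|_{\Gamma_v}$ is reducible, the completion is a continuous principal series attached to its two constituents \cite[Proposition 2.2.1]{BE}. In all cases $t_v(\sigma)$ acts on the completion by $\tr\rho_\pi(\sigma)$. The completion maps to $\hat{H}^0\otimes E$, and $t_v(\sigma)$ is functorial. $\square$

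\subsection{Several places}

Let $\CC$ be the category of duals of locally admissible representations of $G_p$ which lie in $\CC_v$ for every $v$. By Theorem \ref{blocks}, $\cV_v=\Hom(Q_v,-)$ for a projective object $Q_v$ with $\cV_v(Q_v)=\EE_v$. We put
$$
\cV=\Hom_{\CC}(\hat{\otimes}_{v|p}Q_v,-).
$$
This functor is exact, and it is the composite of the $\cV_v$ in any order. See \cite[\S3.3]{Pan} or \cite[Appendix B]{GN} for products of blocks.

\begin{lem}\label{inv}
Let $x$ be as in Theorem \ref{irr}(b). Consider the objects of $\CC$, and the pseudo-compact $\hat{\otimes}_v\EE_v$-modules, on which each $R_v$ acts through $x$. Then $\cV$ is an equivalence between them, after inverting $p$ if $\kappa=E$. It sends the dual of $\Pi_x$ to $\VV\otimes_{\T,x}\kappa$.
\end{lem}

\noindent {\it Proof}. By hypothesis, the restriction of $x$ to $R_v$ is not of the form $\alpha+\alpha\epsilon$. So, among these objects, those with trivial $\SL_2(\Q_p)$-action at $v$ are zero if $\kappa=k$, and are killed by a fixed power of $p$ if $\kappa=E$. Apply Theorem \ref{blocks}(ii), one place at a time. The dual of $\Pi_x$ is $M\otimes_{\T,x}\kappa$, and $\cV$ is exact. $\square$

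\section{Theorem \ref{main} $\Rightarrow$ Theorems \ref{irr} and \ref{endo}}

\subsection{Irreducible points}

The identity in Theorem \ref{main}(b) says that $g+\psi(g)g^{-1}=t(g)$. Since $p$ is odd, an action of $\Gamma$ satisfies it exactly when it factors through $\RR$. So $\VV$ is a module over $\RR^{\otimes d}$, the tensor power over $\T$.

In case (a) of Theorem \ref{irr} we have $\RR=M_2(\T)$, and the claim is Morita equivalence. In case (b), the fiber $\VV\otimes_x\kappa$ is finite-dimensional, and it is nonzero because $\VV$ is faithful. If $\rho_x$ is irreducible, then $\RR\otimes_x\kappa=M_2(\kappa)$, so the fiber is a sum of copies of $\rho_x^{\boxtimes d}$. If $\rho_x$ is reducible, a simple quotient of the fiber is a character of $\Gamma^d$ which is a direct summand of $\rho_x^{\boxtimes d}$. In both cases we restrict to $\Gamma_p$ and apply Lemma \ref{inv}. This proves Theorem \ref{irr}.

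\subsection{The Hecke algebra at an endoscopic point}

Let $x$ be as in Theorem \ref{endo}. Let $(A,\p)$ be the completed local ring of $\T[1/p]$ at $x$. By Theorem \ref{main}(a), $A$ has dimension $2d$, and $\VV_A=\VV\otimes_{\T}A$ is a maximal Cohen--Macaulay module. Put
$$
w=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad s=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad H^1=H^1(\Gamma,\chi).
$$
Since $\chi^c=\chi^{-1}$, the projectivization of $\rho_x$ extends to $r:\Gamma_F\to\PGL_2(E)$ with $r(c)=w$. Its adjoint representation is $\eta\oplus\Ind_{\Gamma}^{\Gamma_F}\chi$, where $\eta$ is the quadratic character of $\K/F$. This has no invariants, so $r$ has a universal deformation ring $R$ over $E$.

By class field theory $\dim H^1(\Gamma_F,\eta)=d$. The Euler characteristic formula then gives $H^2(\Gamma_F,\eta)=0$. Together with (2), it also gives $\dim H^1=d$. Hence $R$ is formally smooth of dimension $2d$.

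The element $s$ centralizes $r$, so it induces an involution of $R$. Write $R=R^+\oplus R^-$ for the resulting grading. The involution acts by $+1$ on $H^1(\Gamma_F,\eta)$ and by $-1$ on $H^1$. Thus
$$
R=E[[u_1,\dots,u_d,y_1,\dots,y_d]],\qquad\text{$u_i$ even, $y_i$ odd.}
$$
On $\Gamma$, the universal deformation lifts uniquely to a deformation $\rho_R:\Gamma\to\GL_2(R)$ of $\rho_x$ with determinant $\psi$. A group of order two has trivial $H^1$ in a pro-unipotent group over $E$. So we may conjugate $\rho_R$ to have even diagonal entries and odd off-diagonal entries.

\begin{lem}\label{RT}
There is an isomorphism $R^+\to A$ taking $\tr\rho_R$ to $t$.
\end{lem}

\noindent {\it Proof}. By (\ref{pol}), the rule $\theta(g)=\psi(g)\epsilon(g)^{-1}g^c$ defines an $A$-algebra involution of $\RR_A$ which preserves $t$. It interchanges $\chi_1$ and $\chi_2$. Choose $z\in\RR_A$ with $\chi_1(z)=1$ and $\chi_2(z)=-1$. Replacing $z$ by $(z-\theta z)/2$, we get $\theta z=-z$. Then $t(z)=0$, so $z^2\in1+\p$, and after scaling $z^2=1$. The idempotents $e_1=(1+z)/2$ and $e_2=(1-z)/2$ are interchanged by $\theta$.

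Put $\mathcal{B}=e_1\RR_Ae_2$ and $\tilde{A}=A\oplus\mathcal{B}$. The map $a+b\mapsto a+b+\theta b$ identifies $\tilde{A}$ with the subalgebra $\RR_A^\theta$. The product of $b,b'\in\mathcal{B}$ is then $t(b\,\theta b')\in\p$, which is symmetric in $b$ and $b'$. So $\tilde{A}$ is a commutative, finite, local, $\Z/2$-graded $A$-algebra. The formula
$$
\tilde{\rho}(g)=\begin{pmatrix}t(e_1g)&e_1ge_2\\ \theta(e_2ge_1)&t(e_2g)\end{pmatrix}
$$
defines a deformation of $\rho_x$ to $\tilde{A}$, with $\tilde{\rho}\circ\theta=w\tilde{\rho}w$. Sending $c$ to $w$ extends its projectivization to a deformation of $r$. The grading involution of $\tilde{A}$ conjugates this deformation by $s$. So the classifying map $R\to\tilde{A}$ is graded, and it restricts to a map $R^+\to A$ taking $\tr\rho_R$ to $t$.

This map is onto, since the values of $t$ generate $A$ topologically. Its source is a domain of dimension $2d=\dim A$, so it is an isomorphism. $\square$

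\medskip

\noindent We identify $A$ with $R^+$. Then $R^-/\p R^-$ is the dual $(H^1)^*$. Evaluating at $h\in H^1$, the upper right entry of $\rho_R$ becomes a cocycle representing $h$. The lower left entry becomes a cocycle representing the conjugate class $h^c\in H^1(\Gamma,\chi^{-1})$. Neither is a coboundary unless $h=0$. It follows that
\begin{equation}\label{order}
\rho_R(\RR_A)=\begin{pmatrix}R^+&R^-\\R^-&R^+\end{pmatrix}.
\end{equation}
Indeed, the left side is contained in the right side. What we just said gives equality modulo $\p$, and Nakayama's lemma applies.

\subsection{The eigenspace}

Grade $\rho_R=R^2$ by making the first basis vector even and the second odd. Then $\rho_R^{\boxtimes d}$, the tensor power over $R$, has a basis $f_\Phi$ with $f_\Phi$ of parity $\sgn\Phi$. Here the $v$-th factor of $f_\Phi$ is the first basis vector exactly when $\vv\in\Phi$. The even and odd parts of $\rho_R^{\boxtimes d}$ are $A[\Gamma^d]$-modules.

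\begin{prop}\label{evenodd}
$\VV_A\simeq\big((\rho_R^{\boxtimes d})^+\big)^{m_+}\oplus\big((\rho_R^{\boxtimes d})^-\big)^{m_-}$ for some $m_\pm\geq0$, not both zero.
\end{prop}

\noindent {\it Proof}. Let $Y\subset\Spec R$ be the locus $y_1=\dots=y_d=0$. Let $W$ be the graded module of sections of $\VV_A\otimes_AR$ outside $Y$. The image of $Y$ in $\Spec A$ has codimension $d\geq2$, and $\VV_A$ is maximal Cohen--Macaulay. So $W^+=\VV_A$.

By (\ref{order}), $\rho_R$ is absolutely irreducible outside $Y$, and there it identifies $\RR\otimes_{\T}R$ with $M_2(R)$. So $M_2(R)^{\otimes d}$ acts on $W$, compatibly with the gradings. By Morita equivalence, $W=\NN\otimes_R\rho_R^{\boxtimes d}$ for a graded $R$-module $\NN$. Taking even parts,
$$
\VV_A=\bigoplus_\Phi\NN^{\sgn\Phi}f_\Phi .
$$
Both signs occur, so $\NN$ is finitely generated and maximal Cohen--Macaulay over $A$, and hence over $R$. Since $R$ is regular, $\NN$ is free. It has a homogeneous basis, with $m_+$ even and $m_-$ odd elements. $\square$

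\medskip

\noindent Put $L_\pm=(\rho_R^{\boxtimes d})^\pm\otimes_AE$. Let $\Pi_\pm$ be the Banach representation whose dual corresponds to $L_\pm|_{\Gamma_p}$ under Lemma \ref{inv}. Then $\Pi_x\simeq\Pi_+^{m_+}\oplus\Pi_-^{m_-}$. Explicitly,
$$
L_\pm=\bigoplus_{\sgn\Phi=\pm}Ef_\Phi\ \oplus\bigoplus_{\sgn\Phi=\mp}(H^1)^*f_\Phi .
$$
Let $\chi_\Phi$ be the character of $\Gamma_p$ whose $v$-component is $\chi_1$ if $\vv\in\Phi$, and $\chi_2$ otherwise. It corresponds to $\pi_\Phi$. These characters are distinct, by (1).

The diagonal entries of $\rho_R$ act on $L_\pm$ through $\chi_1$ and $\chi_2$. The off-diagonal entries map the first sum to the second. They kill the second, because $R^-R^-\subset\p$. We obtain
$$
0\longrightarrow\bigoplus_{\sgn\Phi=\mp}\chi_\Phi\otimes(H^1)^*\longrightarrow L_\pm\longrightarrow\bigoplus_{\sgn\Phi=\pm}\chi_\Phi\longrightarrow0,
$$
which gives the exact sequence of Theorem \ref{endo}.

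\medskip

\noindent It remains to compute $\Hom_{G_p}(\pi_\Phi,\Pi_\pm)=\Hom_{\Gamma_p}(L_\pm,\chi_\Phi)$. This is a line if $\sgn\Phi=\pm$. Otherwise it is the space of $h\in H^1$ for which the pushout of the sequence along $h:\chi_\Phi\otimes(H^1)^*\to\chi_\Phi$ splits. The component of this pushout at $\chi_{\Phi'}$ is split unless $\Phi'$ differs from $\Phi$ at exactly one place $v$. In that case its class is $h|_{\Gamma_v}$ if $\vv\in\Phi$, and $h^c|_{\Gamma_v}$ if $\vv\notin\Phi$. So the pushout splits exactly when $h$ vanishes at every place of $\Phi$, that is, when $h\in\Sel_\Phi(\chi)$. This proves Theorem \ref{endo}.

\subsection{Geometric points}

We prove Corollary \ref{FM}. The character $\chi$ is algebraic and pure of weight zero, and its Hodge--Tate weights are nonzero. This gives (1).

By the parity condition, $\chi=\mu/\mu^c$ for an algebraic Hecke character $\mu$ of $\K$. Its automorphic induction is a regular algebraic cusp form on $\GL(2)_{/F}$ with CM by $\K$. For such a form, the Bloch--Kato Selmer group of the trace-zero adjoint vanishes provided $\K\not\subset F(\zeta_{p^\infty})$ \cite[Theorem 5.4]{NT}. This condition holds because $p$ splits in $\K$. Hence $H^1_f(\K,\chi)=0$.

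The Bloch--Kato condition is vacuous away from $p$, by purity. For $w|p$ the space $H^1(\K_w,\chi)$ is a line, and $H^1_f(\K_w,\chi)$ is zero exactly when $w\in\Phi_x$. So $\Sel_{\Phi_x}(\chi)=0$ and $\dim H^1\leq d$. The Euler characteristic formula now gives (2), and
$$
H^1\overset{\sim}{\longrightarrow}\bigoplus_{w\in\Phi_x}H^1(\K_w,\chi).
$$
Thus $\Sel_\Phi(\chi)\neq H^1$ whenever $\Phi$ meets $\Phi_x$. As $d>1$, this happens for CM types of both signs. So neither $\Pi_+$ nor $\Pi_-$ is semisimple, and $\Pi_x$ is not a multiple of $\bigoplus_\Phi\pi_\Phi$.

Theorem \ref{endo} also gives $m_{\sgn\Phi_x}=\dim\Hom(\pi_{\Phi_x},\Pi_x)$. By \cite[Proposition 2.2.1]{BE}, $\pi_{\Phi_x}$ is the universal unitary completion of the locally algebraic representation $\xi\otimes\pi_p$ attached to $\rho_x$. So this dimension is the multiplicity of $\xi\otimes\pi_p$ in $\Pi_x$. That is the classical multiplicity, by \cite[Corollary 1]{CS1}.

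\medskip

\noindent For the examples, take $F=\Q(\sqrt{21})$ and $\K=\Q(\sqrt{-3},\sqrt{-7})$, so that $\K/F$ is unramified at all finite places. Let $U$ be the group of the standard Hermitian form. It is unramified at all finite places. Choose algebraic characters $\chi_1,\chi_2$ with $\chi_i\chi_i^c=\epsilon$, with weights as in the corollary, and ramified only at split places. Take $K_v$ hyperspecial at the inert places, and small enough at the ramified places of the $\chi_i$.

The packet of $\chi_1\oplus\chi_2$ has exactly one member with $K^p$-fixed vectors. By the multiplicity formula \cite{LL,Rog,KMSW}, it is automorphic exactly when a product of local signs is $+1$. The signs at split places are trivial, and those at inert places depend only on $K_v$. The sign at an infinite place changes when the order of the two weights there is reversed. So the product is $\sgn\Phi_x$ times a constant depending only on $K^p$. Choose the weights so that the product is $-1$.

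Now let $\lambda$ be an everywhere unramified algebraic character with $\lambda\lambda^c=1$ and nonzero weights. The signs of these weights can be chosen so that $\chi_1\lambda^{n!}\oplus\chi_2\lambda^{-n!}$ is automorphic of level $K^p$ for all large $n$. These representations have a fixed determinant, and they converge uniformly to $\chi_1\oplus\chi_2$. Since $\T$ is a quotient of a pseudo-deformation ring, the limit is a point of $\T$. Its classical multiplicity is zero, so $\pi_{\Phi_x}$ does not embed in $\Pi_x$. This proves Corollary \ref{FM}.

\section{Proof of Theorem \ref{main}}

\subsection{Dimensions of Iwasawa modules}

Let $K_1\subset G_p$ be the product of the first congruence subgroups of the groups $\SL_2(\Z_p)$. It is uniform of dimension $3d$. Put $\Lambda=\OO[[K_1]]$. Let $Z$ be the center of $G$. Then $K_1$ acts on $Z(\A_f)G(\Q)\backslash G(\A_f)/K^p$ with finitely many orbits. The stabilizers are finite, hence trivial. So $M$ is a nonzero finite free $\Lambda$-module.

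\medskip

\noindent The ring $\Lambda$ is Auslander regular. A nonzero finitely generated module $N$ has a dimension $\dim_\Lambda N=3d+1-j(N)$, where $j(N)$ is its grade. This is also the Krull dimension of an associated graded module. We use the following standard properties; see \cite{Ven}.
\begin{itemize}
\item[(D1)] The dimension of an extension is the maximum of the dimensions of its terms. Also $\dim_\Lambda N\leq\dim_\Lambda(N/\varpi N)+1$.
\item[(D2)] If $y$ is an injective endomorphism of $N\neq0$, then $\dim_\Lambda(N/yN)<\dim_\Lambda N$.
\item[(D3)] A nonzero submodule of a module of projective dimension at most $n$ has dimension at least $3d+1-n$.
\end{itemize}
The dual of an infinite-dimensional irreducible admissible $k$-representation of $\GL_2(\Q_p)$ has dimension one \cite{Mo}.

\medskip

\noindent Below, a \emph{subquotient} of $M$ means one stable under $\T$ and $G_p$.

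\begin{lem}\label{upper}
Let $S$ be a nonempty set of places above $p$. Let $N$ be a subquotient of $M$ killed by $\m_v$ for all $v\in S$. Then $\dim_\Lambda N\leq3d-2|S|$. If $|S|=d$, then $N$ has finite length, and its constituents are dual to tensor products of irreducible representations.
\end{lem}

\noindent {\it Proof}. Let $v\in S$. Modulo $\m_v$, the endomorphism ring in Theorem \ref{blocks}(i) is finite-dimensional, so its radical is nilpotent. Hence the $G_v$-socle filtration of $N^\vee$ is finite. It is stable under $G_p$. Its graded pieces are finite sums of representations $\pi_v\otimes\pi'$, with $\pi_v$ absolutely irreducible and $\pi'$ an admissible $k$-representation of the other factors. Repeat this for each place in $S$. A place in $S$ then contributes at most $1$ to the dimension, and every other place at most $3$. $\square$

\medskip

\noindent By Proposition \ref{ss}, the lemma applies to $M/\m M$ with $|S|=d$. So $\VV/\m\VV=\cV(M/\m M)$ is finite. Since $\VV$ is compact, it is finitely generated over $\T$.

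\medskip

\noindent Any subquotient $N$ has a finite filtration whose graded pieces are subquotients that are torsion-free modules over domains $\T/\q$. To see this, take $\q$ maximal among the annihilators of nonzero elements, begin with $N[\q]$, and use that $N$ is Noetherian over $\Lambda$. In particular $N$ has finitely many associated primes in $\T$.

\begin{lem}\label{lower}
If $N$ is a subquotient of $M$ with $\cV(N)\neq0$, then
$$
\dim_{\T}\cV(N)\leq\dim_\Lambda N-d .
$$
\end{lem}

\noindent {\it Proof}. We induct on $\dim_{\T}\cV(N)$. By exactness we may assume that $N$ is torsion-free over $\T/\q$. Then so is $\cV(N)$.

Suppose $\q=\m$. By Lemma \ref{upper}, $N$ has finite length, and it has a constituent dual to some $\otimes_v\pi_v$ which is not killed by $\cV$. Every $\pi_v$ is then infinite-dimensional, so $\dim_\Lambda N\geq d$.

Otherwise choose $y\in\m\setminus\q$. The dimension of $\cV(N/yN)=\cV(N)/y\cV(N)$ is exactly one less than that of $\cV(N)$. Conclude by induction and (D2). $\square$

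\subsection{Regular sequences}

\begin{lem}\label{reg}
The ideal $\m$ contains an $M$-regular sequence of length $2d+1$. If $\ee_v\neq R_v$, then $\ee_v$ contains an $M$-regular sequence of length $2$.
\end{lem}

\noindent {\it Proof}. Let $I$ be either ideal, and let $y_1,\dots,y_n$ be an $M$-regular sequence in $I$ that cannot be extended. The nonzero module $M/(y_1,\dots,y_n)M$ has projective dimension at most $n$ over $\Lambda$. By prime avoidance, its $I$-torsion submodule $N$ is nonzero. By (D3), $n\geq3d+1-\dim_\Lambda N$.

If $I=\m$, Lemma \ref{upper} gives $\dim_\Lambda N\leq d$. If $I=\ee_v$, then $N/\varpi N$ is killed by a power of $\m_v$. In that case Lemma \ref{upper} and (D1) give $\dim_\Lambda N\leq3d-1$. $\square$

\medskip

\noindent {\it Proof of Theorem \ref{main}(a)}. Exact functors preserve regular sequences. Let $M'$ be obtained from $M$ by applying some of the $\cV_u$ with $u\neq v$. By Lemma \ref{reg},
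$$
\Hom_{\CC_v}(S,M')=\Ext^1_{\CC_v}(S,M')=0
$$
for every object $S$ killed by $\ee_v$. So morphisms into $M'$ are the same in $\CC_v$ and in the quotient category. By Theorem \ref{blocks}(ii), $\cV_v$ is bijective on them. A morphism then commutes with the groups at the other places if and only if its image does. Treating the places in turn, we get the isomorphism in (a).

Taking $N=M$ shows that $\VV$ is faithful. It has depth at least $2d+1$ by Lemma \ref{reg}, and dimension at most $2d+1$ by Lemma \ref{lower}. $\square$

\subsection{Ordinary parts}

Fix $v|p$. Let $\II\subset\EE_v$ be the two-sided ideal generated by commutators. It is finitely generated over $R_v$. Thus $\VV/\II\VV$ is the largest quotient of $\VV$ on which $\Gamma_v$ acts through its abelianization. The next result is the global input.

\begin{prop}\label{ord}
There is a quotient $N_v$ of $M$ with the following properties.
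\begin{itemize}
\item[(i)] $\dim_\Lambda N_v\leq3d$.
\item[(ii)] The surjection $\VV\to\cV(N_v)$ factors through $\VV/\II\VV$, and the kernel of $\VV/\II\VV\to\cV(N_v)$ is killed by $\ee_v^2$.
\item[(iii)] Let $\delta(\sigma)$ be the operator by which $\sigma\in\Gamma_v$ acts on $\cV(N_v)$, and put $\delta'=\psi\delta^{-1}$. For all $g\in\Gamma$ and $\sigma,\sigma'\in\Gamma_v$, the operator
$$
t\Big(g\,\big(\sigma-\delta'(\sigma)\big)\big(\sigma'-\delta(\sigma')\big)\Big)
$$
is zero on $\cV(N_v)$. Here $t$ is expanded by linearity, treating $\delta'(\sigma)$ and $\delta(\sigma')$ as scalars.
\end{itemize}
\end{prop}

\noindent {\it Proof}. Let $W$ be a compact $\OO[[\Gamma_v^{ab}]]$-module. Its Pontryagin dual $W^\vee$ is a module over the same ring, by transposition. Let $\mathrm{diag}(a,b)$ act on $W^\vee$ as $\zeta_v(b)$ times the class of $a/b$ in $\Gamma_v^{ab}$. Let $I(W)$ be the dual of the smooth induction $\Ind(W^\vee)$. Then, naturally in $W$,
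\begin{equation}\label{VI}
\cV_v(I(W))=W .
\end{equation}
Indeed, if $W$ is a local factor of $\OO[[\Gamma_v^{ab}]]$, exactness shows that $\cV_v(I(W))$ is free of rank one over $W$. The character by which $\Gamma_v$ acts is the tautological one at each $\bar{\Q}_p$-point, hence everywhere. The general case follows from a presentation.

\medskip

\noindent Let $\Ord$ be Emerton's ordinary part functor for the lower triangular Borel of $G_v$. It is right adjoint to $\Ind$. Moreover $\Ord H$ is admissible for the product of the diagonal torus of $G_v$ and $\prod_{u\neq v}G_u$ \cite[Theorems 3.3.3 and 4.4.6]{Em2}. We define $N_v$ to be the dual of the image of $\Ind(\Ord H)\to H$. Thus
$$
M\twoheadrightarrow N_v\hookrightarrow I\big((\Ord H)^\vee\big).
$$
Over $\Lambda$, the last term is a finite sum of modules induced from subgroups of $K_1$. Each inducing module is finitely generated, and a unipotent subgroup isomorphic to $\Z_p$ acts trivially on it. So $N_v$ is a torsion $\Lambda$-module, which is (i).

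\medskip

\noindent By (\ref{VI}), $\cV_v(N_v)$ embeds in $(\Ord H)^\vee$. So $\Gamma_v$ acts on it through its abelianization, with $a\in\Q_p^\times$ acting as $\mathrm{diag}(a,1)$. Now take $W=\cV_v(M)/\II\cV_v(M)$, and let $f:\cV_v(M)\to W$ be the projection. Let $a\in\ee_v^2$. By (\ref{lift}) and (\ref{VI}), $af$ comes from a map $M\to I(W)$. By adjunction, this map factors through $N_v$. So $a$ kills the kernel of $W\to\cV_v(N_v)$. Applying the remaining functors $\cV_u$ gives (ii).

\medskip

\noindent For (iii) it is enough to show that the operator kills $\Ord H$, where $\delta(a)$ means $\mathrm{diag}(a,1)$. The module $H$ embeds in the locally constant $E/\OO$-valued functions on $G(\Q)\backslash G(\A_f)/K^p$. So $\Ord H$ embeds in a direct limit of modules $\mathcal{F}^{ord}\otimes E/\OO$. Here $\mathcal{F}$ is the module of $\OO$-valued functions on one of the finite sets $G(\Q)\backslash G(\A_f)/K_pK^p$, and $\mathcal{F}^{ord}$ is its ordinary summand at $v$. It therefore suffices to prove the identity on $\mathcal{F}^{ord}\otimes\bar{\Q}_p$.

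This space is a sum of contributions from automorphic representations $\pi$ of trivial weight. The ordinary part of $\pi_v$ is at most a line. If it is a line, the torus acts on it by a smooth unitary character $\delta\otimes\delta'\epsilon^{-1}$, and $\pi_v$ is a quotient of the smooth induction of this character. Here $\delta\delta'=\det\rho_\pi|_{\Gamma_v}$. Local-global compatibility at $p$ and weak admissibility give
$$
0\longrightarrow\delta'\longrightarrow\rho_\pi|_{\Gamma_v}\longrightarrow\delta\longrightarrow0 .
$$
Hence $(\rho_\pi(\sigma)-\delta'(\sigma))(\rho_\pi(\sigma')-\delta(\sigma'))=0$. Multiply by $\rho_\pi(g)$ and take the trace. $\square$

\subsection{The action at the generic points}

\begin{lem}\label{generic}
At every associated prime of $\VV$, the pseudo-character $t|_{\Gamma_v}$ is absolutely irreducible.
\end{lem}

\noindent {\it Proof}. Let $\q$ be an associated prime. Then $\dim\T/\q=2d+1$, and $\q\not\supset\ee_v\T$ by Lemma \ref{reg}. Suppose $t|_{\Gamma_v}$ is reducible at $\q$. The geometric fiber of $\VV$ at $\q$ is nonzero, and its $\Gamma_v$-constituents are characters. So $\q$ lies in the support of $\VV/\II\VV$. By Proposition \ref{ord}(ii), it lies in the support of $\cV(N_v)$. But this support has dimension at most $2d$, by Proposition \ref{ord}(i) and Lemma \ref{lower}. $\square$

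\medskip

\noindent Put $\RR_v=\EE_v\otimes_{R_v}\T$. It acts on $\VV$ by Proposition \ref{ss}, and it maps to $\RR$. Where $t|_{\Gamma_v}$ is absolutely irreducible, $\RR_v\to\RR$ is a map between Azumaya algebras of rank four, so it is an isomorphism there.

Let $\mathcal{Q}$ be the localization of $\T$ at the elements that are regular on $\VV$. By Lemma \ref{generic}, the action of $\RR_v$ on $\VV\otimes\mathcal{Q}$ extends uniquely to $\RR$, and $\RR$ acts through the $\mathcal{Q}$-span of $\Gamma_v$. Since $\VV\subset\VV\otimes\mathcal{Q}$, this proves the uniqueness and the commutativity in Theorem \ref{main}(b). The map $\Gamma\to\RR$ is continuous. So only the following remains.

\subsection{Integrality}

\begin{prop}\label{stable}
$\VV$ is stable under $\RR$.
\end{prop}

\noindent {\it Proof}. The module $\VV'=\RR\VV\subset\VV\otimes\mathcal{Q}$ is finitely generated over $\T$. We will show that $\VV'/\VV$ is killed by a power of $\ee_v$. This suffices. Indeed, Lemma \ref{reg} then gives $\Ext^1_{\T}(\VV'/\VV,\VV)=0$. So the torsion module $\VV'/\VV$ is a direct summand of $\VV'\subset\VV\otimes\mathcal{Q}$, and it must vanish.

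\medskip

\noindent If the support of $\VV'/\VV$ contains a prime not containing $\ee_v\T$, then it contains such a prime $\q$ with $\dim\T/\q\leq1$. The residue field of $\q$ is a finite or local field. Since $\VV'=\VV$ wherever $t|_{\Gamma_v}$ is absolutely irreducible, at $\q$ we have
$$
t|_{\Gamma_v}=\delta_1+\delta_2,\qquad\delta_1/\delta_2\neq1,\epsilon^{\pm1}.
$$
Let $A$ be the completion of $\T_\q$, enlarged by a finite \'etale local extension so that the $\delta_i$ are defined over its residue field $\kappa$. We reach a contradiction by proving that $\VV'_A=\VV_A$.

\medskip

\noindent {\it The local algebra}. Choose $\sigma_0\in\Gamma_v$ with $\delta_1(\sigma_0)\neq\delta_2(\sigma_0)$. Its characteristic polynomial has roots $\lambda_i\in A$ lifting the $\delta_i(\sigma_0)$. Put
$$
e_1=\frac{\sigma_0-\lambda_2}{\lambda_1-\lambda_2},\qquad e_2=\frac{\sigma_0-\lambda_1}{\lambda_2-\lambda_1},\qquad V_i=e_i\VV_A .
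$$
By \cite[Theorem 1.5.5]{BC}, $\Hom_A(e_1\RR_{v,A}e_2,\kappa)$ embeds in $H^1(\Gamma_v,\delta_1/\delta_2)$. The cocycles are continuous, because $\RR_v$ is a finite $\T$-module. By local duality and the Euler characteristic formula for $\Q_p$, this cohomology group is a line. The same holds with the indices exchanged. Therefore
$$
e_1\RR_{v,A}e_2=Ab,\qquad e_2\RR_{v,A}e_1=Ab'
$$
for some elements $b$ and $b'$. The element $\tau=t(bb')$ cuts out the locus where $t|_{\Gamma_v}$ is reducible. By Lemma \ref{generic} and flatness, $\tau$ is regular on $\VV_A$, and $\VV'_A\subset\VV_A[1/\tau]$.

\medskip

\noindent {\it The ordinary relation}. The submodule $bV_2\oplus V_2$ of $\VV_A$ is stable under $\Gamma_v$. The quotient $V_1/bV_2$ is killed by $\tau$, and $\sigma\in\Gamma_v$ acts on it by the scalar $t(e_1\sigma)$. So it is a quotient of $(\VV/\II\VV)_A$. Since $\ee_vA=A$, Proposition \ref{ord}(ii) shows that it is a quotient of $\cV(N_v)_A$.

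Hence the relation in Proposition \ref{ord}(iii) holds on $V_1/bV_2$, where $\delta$ and $\delta'$ act by scalars and $\delta(\sigma_0)=\lambda_1$. By linearity, we may replace $g$ in that relation by any element of $\RR_A$. Take $g=y\in e_2\RR_Ae_1$ and $\sigma'=\sigma_0$. We have $\sigma_0-\lambda_1=(\lambda_2-\lambda_1)e_2$ and $ye_2=0$. So the relation says that $t(y\,e_1\sigma e_2)$ kills $V_1/bV_2$. The elements $e_1\sigma e_2$, for $\sigma\in\Gamma_v$, span $Ab$. We conclude that
\begin{equation}\label{key}
t(yb)\,V_1\subset bV_2\qquad\text{for all }y\in e_2\RR_Ae_1 .
\end{equation}

\medskip

\noindent {\it Conclusion}. Let $m\in V_1$ and $y\in e_2\RR_Ae_1$. A priori $ym$ lies in $V_2[1/\tau]$. By (\ref{key}) there is $m'\in V_2$ with
$$
b(ym)=(by)m=t(yb)\,m=bm' .
$$
Multiplying by $b'$ gives $\tau\cdot ym=\tau m'$. So $ym=m'$ lies in $V_2$. Thus $e_2\RR_Ae_1$ preserves $\VV_A$. The roles of $\delta_1$ and $\delta_2$ were symmetric, so $e_1\RR_Ae_2$ preserves it too. Since $e_i\RR_Ae_i=Ae_i$, we get $\VV'_A=\VV_A$. $\square$

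\medskip

\noindent This proves Theorem \ref{main}(b).

\subsection{Permuting the places}

We may assume $d\geq2$. Let $X^{irr}\subset\Spec\T$ be the open set where $t$ is absolutely irreducible as a pseudo-character of $\Gamma$.

\begin{lem}\label{red}
The complement of $X^{irr}$ has dimension at most $d+1$.
\end{lem}

\noindent {\it Proof}. Let $\q$ be a prime in the complement. Write $t=\chi_1+\chi_2$ over a domain finite over $\T/\q$. Then $\chi_2=\psi/\chi_1$. By (\ref{pol}), either $\chi_1\chi_1^c=\epsilon$ or $\chi_1^c/\chi_1=\epsilon/\psi$. So $\chi_1$ takes values in $\OO$ on one of the subgroups $(1\pm c)\Gamma^{ab}$. By class field theory, both quotients $\Gamma^{ab}/(1\pm c)\Gamma^{ab}$ have $\Z_p$-rank at most $d$. The closed $\OO$-algebra generated by the values of $\chi_1$ therefore has dimension at most $d+1$. It contains $\T/\q$ and is finite over it. $\square$

\medskip

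\noindent {\it Proof of Theorem \ref{main}(c)}. We have $d+1\leq(2d+1)-2$, and $\VV$ is Cohen--Macaulay of dimension $2d+1$. So Lemma \ref{red} gives
$$
\VV=H^0(X^{irr},\VV).
$$
\'Etale locally on $X^{irr}$, we have $\RR=\End(\rho)$ for a vector bundle $\rho$ of rank two. Permuting the tensor factors defines a homomorphism from $S_d$ to the units of $\RR^{\otimes d}=\End(\rho^{\otimes d})$. It does not depend on the choice of $\rho$, so it descends to $X^{irr}$. Through it, $S_d$ acts on $H^0(X^{irr},\VV)=\VV$. Conjugation by this action permutes the $d$ copies of $\Gamma$. $\square$

\end{document}
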